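\documentclass[conference,a4paper,onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{fact}{Fact}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\epsilon}
\newcommand{\U}{\mathcal{U}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\Ib}{\bar I}
\newcommand{\ip}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title{Cascade Channel Synthesis Without Secrecy Is Uncomputable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Three nodes are connected in a line. The first observes an iid sequence $X^n$, and the other two must produce $Y^n$ and $Z^n$ so that the triple is close in total variation to an iid sequence with a prescribed distribution. Satpathy and Cuff found a single-letter rate region for this task when the messages must be independent of the sequences, and left open the problem without this secrecy requirement. We show that the open problem has no computable solution. For every fixed rate of common randomness, no algorithm approximates the minimum total communication rate to within any fixed number of bits, even for rational distributions with full support. Hence no single-letter or finite-letter formula with computable cardinality bounds describes the region, exactly or up to a constant gap. The proof embeds a nonlocal game in the covariance structure of long classical codes and applies $\mathrm{MIP}^*=\mathrm{RE}$.
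\end{abstract}

\section{Introduction}

One way to measure correlation is to ask how much communication it takes to produce it. For two nodes the answer is known. It is Wyner's common information \cite{Wyner} if the nodes share no randomness, mutual information if they share enough, and a single-letter tradeoff in between \cite{DCS,Bennett}. A long-standing aim is to extend this theory, called channel synthesis or strong coordination \cite{coord}, to networks.

The natural first network is the three-node cascade. Satpathy and Cuff \cite{SC} solved it under the requirement that the messages reveal nothing about the actions. They also showed that the obvious adaptation of their region is not optimal once this requirement is dropped, and suggested that another auxiliary variable might be needed. Bloch and Kliewer \cite{BK} gave inner and outer bounds. Vellambi, Kliewer and Bloch \cite{VKB} developed a layered scheme and proved it optimal in three cases: common randomness is plentiful, the relay forwards a deterministic function of what it receives, or there is no common randomness and the actions form a Markov chain along the line.

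We show that no formula of this kind solves the general case. The minimum sum rate cannot be approximated by any algorithm. Secrecy is therefore what makes the problem of \cite{SC} tractable.

Earlier negative results in classical information theory are of a different nature. Capacity is uncomputable for channels with memory \cite{EP}, which Agarwal \cite{Agarwal} used to exclude finite-letter formulas for them. Li \cite{LiNC} proved that exact solvability of network coding is undecidable, with the network as part of the input. Recent work shows that particular inner bounds, those of Marton \cite{HLL} and of Zhang and Berger \cite{ZBtight}, are not tight. Our network is fixed and memoryless, errors that vanish asymptotically are allowed, and the result excludes every computable formula.

The source of undecidability is $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIPRE}. We reach it through a two-description problem in the style of \cite{EGC,ZB}, and then a Gaussian instance of that problem. The main difficulty is a converse showing that every code for the Gaussian instance, of any length, yields finite matrices that perform equally well. It uses relaxed common information \cite{GS}, the perturbative link with maximal correlation \cite{AGKN}, stochastic localization \cite{Eldan,EM} and an auxiliary observation in the manner of Ozarow \cite{Ozarow}.

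Section III states the result, and Section IV gives its consequences and the hard instances. Sections V and VI contain the converse and achievability proofs.

\section{Preliminaries and Problem Definition}

\subsection{Notation}

Logarithms are natural and $[m]=\{1,\dots,m\}$. A real input to an algorithm is a program that produces rational approximations to it.

For random vectors in $\R^N$ we write $\ip{a,b}=\E[a^Tb]/N$, and for random $N\times N$ matrices $\ip{A,A'}=\E\tr(A^TA')/N$. The associated norms are denoted $\|\cdot\|$, and $\Ib=I/N$ is normalized mutual information. For complex $n\times n$ matrices, $\tau=\tr/n$ and $\|A\|^2=\tau(A^*A)$. A contraction has operator norm at most one. The letter $C$ and the notation $O(\cdot)$ stand for constants that can be computed from the data named in each subsection. They never depend on the blocklength.

\subsection{Problem-Specific Definitions}

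\begin{definition}
Let $Q$ be a pmf of $(X,Y,Z)$ on finite alphabets. Node 1 observes $X^n\sim Q_X^n$, and all nodes share $J_0$, which is uniform and independent of $X^n$. A \emph{code} consists of kernels
\[
P(j_1|x^n,j_0),\qquad P(y^n,j_2|j_1,j_0),\qquad P(z^n|j_2,j_0),
\]
where $J_i$ takes at most $e^{nR_i}$ values. The \emph{rate region} is the closure of the set of triples $(R_0,R_1,R_2)$ for which there are codes with $\|P_{X^nY^nZ^n}-Q^n\|_{TV}\to0$. The least $R_1+R_2$ in the region at a given $R_0$ is denoted $R^*(Q,R_0)$.
\end{definition}

This is the problem of \cite[Sec.~VII-B]{SC}. Node 2 may use the same local randomness for its action and its message, which is the unrestricted mode of \cite{VKB}. We also need two auxiliary problems.

\begin{definition}
For finite sets $\cS,\U$ and a cost $c:\U^2\times\cS\to\R$, let
\[
\Psi(c)=\inf\frac1n\Big[I(U^n;V^n)+I(U^n,V^n;S^n)+\sum_{i=1}^n\E\,c(U_i,V_i,S_i)\Big].
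\]
The infimum is over all $n$ and all joint laws under which $S^n$ is uniform on $\cS^n$.
\end{definition}

\begin{definition}
Let $B$ and $D$ be real $d\times d$ matrices, with $B$ antisymmetric and invertible and $D$ symmetric. For $N=nd$ let them act on $\R^N$ as $B\otimes I_n$ and $D\otimes I_n$. Put
\[
f(K)=\frac1N\Big[\tfrac12\tr\big(KB(I-K)B^T\big)-\tr(KD)\Big].
\]
Let $F(B,D)\ge0$ be the supremum of $f(K)$ over all $n$ and all real symmetric $N\times N$ matrices with $0\preceq K\preceq I$.
\end{definition}

\section{Main Result}

\begin{theorem}\label{thm}
Fix $R_0\ge0$ and $b>0$. No algorithm, given finite alphabets and a rational pmf $Q$ with full support, always outputs a number within $b$ of $R^*(Q,R_0)$.
\end{theorem}

The theorem follows from three reductions.

\begin{proposition}\label{p1}
From $(\cS,\U,c)$ and $\zeta>0$ one can compute a number $a$ and finitely many rational pmfs $Q_j$ with full support such that $|\min_jR^*(Q_j,0)-a-\Psi(c)|\le\zeta$.
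\end{proposition}

\begin{proposition}\label{p2}
From $(B,D)$ and $\zeta>0$ one can compute $(\cS,\U,c)$ and numbers $a$ and $a'>0$ such that $|(a-\Psi(c))/a'-F(B,D)|\le\zeta$.
\end{proposition}

\begin{proposition}\label{p3}
From a Turing machine one can compute $(B,D)$ and numbers $a$ and $\zeta>0$ such that $F(B,D)\ge a+\zeta$ if the machine halts and $F(B,D)\le a-\zeta$ otherwise.
\end{proposition}

\begin{IEEEproof}[Proof of Theorem \ref{thm}]
Node 1 can generate $J_0$ and send it over both links, so
\begin{equation}\label{cr}
R^*(Q,0)-2R_0\le R^*(Q,R_0)\le R^*(Q,0).
\end{equation}
Grouping symbols, and padding the last group, gives $R^*(Q^k,0)=kR^*(Q,0)$. Running the supposed algorithm on $Q^k$ would therefore give $R^*(Q,0)$ to within $(b+2R_0)/k$ for every $k$. By Propositions \ref{p1} and \ref{p2}, we could then compute $\Psi$ and $F$ to any precision. By Proposition \ref{p3}, we could decide the halting problem.
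\end{IEEEproof}

\section{Observations and Examples}

Call a description of a region \emph{finite-letter} if an algorithm maps $Q$ to the following data.
\begin{itemize}
\item A compact set of pmfs on a finite alphabet, defined by rational polynomial equations and inequalities. This covers Markov chains and prescribed marginals.
\item Finitely many constraints, each bounding a nonzero, nonnegative rational combination of the rates from below by a rational combination of joint entropies.
\end{itemize}
The region described is the convex hull of the nonnegative triples that satisfy the constraints for some pmf in the set. The secure region of \cite{SC} has this form. So do the schemes of \cite{BK,VKB} and their $k$-letter extensions, whenever $k$ and the cardinality bounds are computable from $Q$.

\begin{corollary}
No finite-letter description equals the rate region for every $Q$, or stays within a fixed distance of it.
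\end{corollary}

\begin{IEEEproof}
By \eqref{cr}, $R^*(Q,0)$ is the minimum of $2R_0+R_1+R_2$ over the rate region. For a finite-letter description this minimum is computable. Indeed, the value of the linear program has a computable modulus of continuity in the pmf, and Tarski's procedure decides which cells of a fine grid contain a feasible pmf.
\end{IEEEproof}

The corollary does not apply to formulas with unbounded auxiliary alphabets, such as the first-order formulas of \cite{LiFO}. We now describe the instances behind the three propositions.

\subsection{Hitting a Pair of Lines}\label{lines}

After shifting and slightly perturbing $c$, assume that $\rho(u,v,s)=e^{-c(u,v,s)}$ is rational and at most $1/2$. Take an integer $L\ge2$, put $k=L|\U|$, and identify $\U\times[L]$ with a subset of $\mathbb F_q$ for a prime $q\ge k$.

A \emph{tag} is a pair $(j,a)\in(\U\times[L])\times\mathbb F_q$, and its \emph{label} is the $\U$-component of $j$. A \emph{line} is a set of $k$ tags of the form $\{(j,\alpha j+\beta)\}$. There are $q^2$ lines, each tag lies on $q$ of them, and two lines share at most one tag.

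The actions $X$ and $Z$ are lines. The action $Y=(S,E)$ consists of $S\in\cS$ and a set $E$ of ordered pairs of tags, called \emph{edges}. We say that there is a \emph{miss} if $E\cap(X\times Z)=\emptyset$.

Under the reference law $\mu$, the variables $X,Y,Z$ are independent and $X,S,Z$ are uniform. Given $S=s$, each pair of tags with labels $(u,v)$ is an edge independently with probability $\rho(u,v,s)$.

The \emph{planted} law $P_{uvs}$ sets $S=s$ and picks uniform tags $t,t'$ with labels $u,v$. It draws $X$ and $Z$ uniformly among the lines through $t$ and $t'$, draws $E$ from $\mu(\cdot|s)$, and inserts the edge $(t,t')$. Its density with respect to $\mu(\cdot|s)$ is the number of edges in $X\times Z$ with labels $(u,v)$, divided by $L^2\rho(u,v,s)$. That number is binomial under $\mu$, so the second moment of the density gives
\begin{equation}\label{hide}
D\big(P_{uvs}\,\|\,\mu(\cdot|s)\big)\le\zeta_L:=e^{\max c}/L^2 .
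\end{equation}
For a rational pmf $\pi$ on $\U^2\times\cS$ with uniform $S$-marginal and a rational $\lambda\in(0,1)$, the target is
\[
Q_\pi=(1-\lambda)\sum_{u,v,s}\pi(u,v,s)P_{uvs}+\lambda\mu .
\]
It has full support, its probability of a miss is at most $\lambda$, and $D(Q_\pi\|\mu)\le\zeta_L$. To avoid misses cheaply, each message will have to name a tag. By \eqref{hide}, the actions reveal little about the labels of these tags beyond what $S$ reveals.

\subsection{Splitting a Gaussian Vector}\label{gauss}

Given $(B,D)$ and a small rational $\e>0$, put
\[
\theta=\e^{0.9},\qquad\eta=\e^{1.05},\qquad\ell=\log(1/\e),\qquad\tilde B=B+(\eta/\e)I .
\]
Let $G=(G_1,\dots,G_n)\sim\mathcal N(0,2I_N)$. For $u,v,g\in\R^d$ define
\[
c_\e(u,v,g)=\tfrac12|g-u-v|^2-\e\,u^T\tilde Bv+\e^2u^TDu .
\]
For random vectors $U,V\in\R^N$, let $\Delta=G-U-V$ and $\delta=\frac1N D(P_{\Delta|UV}\|\mathcal N(0,I)|P_{UV})$. Since $I(U,V;G)=h(G)-h(\Delta|U,V)$,
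\begin{equation}\label{gain}
\begin{gathered}
\Ib(U;V)+\Ib(U,V;G)+\frac1N\sum_i\E\,c_\e(U_i,V_i,G_i)=\tfrac12\log(2e)-\gamma,\\
\gamma:=\e\ip{U,\tilde BV}-\e^2\ip{U,DU}-\Ib(U;V)-\delta .
\end{gathered}
\end{equation}
We will show that the best value of $\gamma$ is $\e^2(F+o(1))$.

To obtain finite alphabets, cut $\R$ into $m$ intervals that are equiprobable under $\mathcal N(0,2)$, and let $S_i\in[m]^d$ be the cell containing $G_i$. Take $\U=(\frac1m\mathbb Z\cap[-m,m])^d$ and $c(u,v,s)=\E[c_\e(u,v,G_1)|S_1=s]$.

\subsection{Nonlocal Games}\label{games}

\begin{fact}[\cite{MIPRE}; see \cite{BCV} for the tracial formulation]\label{mip}
From a Turing machine one can compute finite sets of questions and answers, and rational weights $w_{xa,yb}\ge0$, such that $\mathrm{val}(P)=\sum w_{xa,yb}\,\tau(P_{xa}P_{yb})$ has the following properties. If the machine halts, then $\mathrm{val}(P)=1$ for some $n$ and some projections on $\mathbb C^n$ with $\sum_aP_{xa}=I$ for all $x$. Otherwise $\mathrm{val}(P)\le1/2$ for all $n$ and all $P_{xa}\succeq0$ with $\sum_aP_{xa}=I$.
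\end{fact}

Here $\mathrm{val}(P)$ is the winning probability of a strategy that uses a maximally entangled state.

Introduce three matrices $O^{(1)}_{xa},O^{(2)}_{xa},O^{(3)}_{xa}$ for each $(x,a)$. Put $P^{(i)}_{xa}=(I+O^{(i)}_{xa})/2$ and $T^{(i)}_x=\sum_aP^{(i)}_{xa}-I$. For rational penalties $p_1,p_2$, chosen in Section \ref{matconv}, let
\[
\cH=\re\Big[\sum w_{xa,yb}\,\tau(P^{(1)}_{xa}P^{(2)}_{yb})-p_1\sum_x\tau(T^{(1)}_xT^{(2)}_x)-p_2\sum_{x,a}\sum_{i<i'}\big(1-\tau(O^{(i)}_{xa}O^{(i')}_{xa})\big)\Big].
\]
After renumbering the matrices as $O_1,\dots,O_m$, this reads
\[
\cH=h_0+\sum_jh_j\re\tau(O_j)+\sum_{j<k}w_{jk}\re\tau(O_jO_k).
\]
Choose real or imaginary numbers $\lambda_{jk}=\lambda_{kj}$ with $\lambda_{jk}^2=-(j-k)^2w_{jk}/2$. For a small $\kappa>0$, let $\Lambda$ have diagonal entries $\kappa^2h_j/2$ and off-diagonal entries $\kappa\lambda_{jk}$. With $\Omega=\mathrm{diag}(1,\dots,m)$ and $d=2m$, set
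\[
B=\Omega\otimes\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad
D=-\frac12\left[\re\Lambda\otimes\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\mathrm{Im}\,\Lambda\otimes\begin{pmatrix}0&1\\1&0\end{pmatrix}\right].
\]

To evaluate $F$, write $K=(I+R)/2$, where $R$ is a symmetric contraction. Then $8Nf(K)=\tr(BB^T)+\tr(RBRB)-4\tr(RD)$. Identify $\R^N$ with $\mathbb C^{mn}$, so that $B=i\Omega$. The complex-linear part $R'$ of $R$ contributes only $-\tr(R'\Omega R'\Omega)\le0$, and discarding it leaves a contraction. The remaining part is $z\mapsto S\bar z$ for a complex symmetric contraction $S$, and every such $S$ occurs. Hence
\begin{equation}\label{Fg}
8mF=\sum_jj^2+\sup_{n,S}g(S),\qquad g(S)=\frac1n\big[\tr(S\Omega S^*\Omega)+2\re\tr(S\Lambda^*)\big].
\end{equation}
In terms of $n\times n$ blocks, and with $\Theta=I-SS^*\succeq0$,
\begin{equation}\label{g}
g(S)=\sum_j\Big[j^2-j^2\tau(\Theta_{jj})+\kappa^2h_j\re\tau(S_{jj})\Big]+\sum_{j<k}\Big[4\kappa\re\big(\bar\lambda_{jk}\tau(S_{jk})\big)-(j-k)^2\|S_{jk}\|^2\Big].
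\end{equation}
We write $g_0=\sum_jj^2+\kappa^2\big(\sum_{j<k}|w_{jk}|-h_0\big)$.

\section{Converse}

\subsection{Messages Must Name Tags}\label{tagconv}

We use the notation of Section \ref{lines}. The first lemma is a sunflower argument \cite{ER}.

\begin{lemma}\label{box}
One can assign a label $u(\cA)\in\U$ to every family $\cA$ of lines so that the following holds. If $\cA,\cB$ are nonempty families of lines, and every edge set in a family $\cE$ meets $x\times z$ for all $x\in\cA$ and $z\in\cB$, then for all $s$
\[
\mu(\cA)\,\mu(\cB)\,\mu(\cE|s)\le(1+o(1))\,q^{-2}\rho\big(u(\cA),u(\cB),s\big).
\]
Here $o(1)$ tends to zero uniformly, at a computable rate, as $q\to\infty$ with $L$ and $c$ fixed.
\end{lemma}

\begin{IEEEproof}
Put $r=\lceil q^{1/3}\rceil$, $p=1-2^{-k^2}$ and $\nu=p^r$. A set of at most $k^2$ pairs contains an edge with probability at most $p$, and $\nu$ decays faster than any power of $q$. Let $H_\cA$ be the set of tags that lie on at least $r$ lines of $\cA$. Let $u(\cA)$ be the label of one such tag, or arbitrary if there is none.

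If $\cA$ or $\cB$ contains $r$ disjoint lines, then members of $\cE$ meet $r$ fixed disjoint products, so $\mu(\cE|s)\le\nu$ and we are done. Assume otherwise. A line of $\cA$ that avoids $H_\cA$ meets fewer than $kr$ lines of $\cA$, so a greedy selection shows that there are at most $kr^2$ such lines. Therefore $\mu(\cA)\le(|H_\cA|+o(1))/q$, and likewise for $\cB$.

Suppose $h=|H_\cA||H_\cB|\ge1$. For $(t,t')\in H_\cA\times H_\cB$, take $r$ lines $x_i\in\cA$ through $t$ and $r$ lines $z_i\in\cB$ through $t'$. The products $x_i\times z_i$ are disjoint apart from $(t,t')$. So the members of $\cE$ that omit $(t,t')$ have probability at most $\nu$. Consequently
\[
\mu(\cE|s)\le2^{1-h}\rho\big(u(\cA),u(\cB),s\big)+k^2q^2\nu .
\]
The claim follows because $h2^{1-h}\le1$.

Finally, suppose by symmetry that $H_\cA=\emptyset$, so that $\mu(\cA)=o(1/q)$. Fix $x\in\cA$. By the same argument, outside probability $kq\nu$ a member of $\cE$ meets $x\times\{t'\}$ for every $t'\in H_\cB$. Hence $\mu(\cB)\mu(\cE|s)\le(|H_\cB|+1)p^{|H_\cB|}/q+kq\nu=O(1/q)$, and the product is $o(q^{-2})$.
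\end{IEEEproof}

Consider codes for $Q_\pi$ with $R_0=0$. Write $A^n=(X^n,Y^n,Z^n)$ and $J=(J_1,J_2)$. Given $J$, the three sequences are independent. The conditional law of $X^n$ depends only on $J_1$, and that of $Z^n$ only on $J_2$.

For a small $\vartheta>0$, let $\cA_i$, $\cB_i$ and $\cE_i$ be the sets of values with probability at least $\vartheta$ under $P_{X_i|J_1}$, $P_{Z_i|J_2}$ and $P_{E_i|J,S_i}$. Put $U_i=u(\cA_i)$ and $V_i=u(\cB_i)$. Then $U^n$ is a function of $J_1$ and $V^n$ is a function of $J_2$. Let $d_i$ be the sum of the divergences of these three conditional laws from $\mu_X$, $\mu_Z$ and $\mu(\cdot|S_i)$.

Fix $\zeta>0$. Choose $L$ with $\zeta_L\le\zeta$, and then $q$ so that the $o(1)$ in Lemma \ref{box} is at most $\zeta$. Any pmf $P$ satisfies
\[
D(P\|\mu)\ge P(\cA)\log\frac1{\mu(\cA)}-h_2(P(\cA)),
\]
where $h_2$ is binary entropy. The alphabets are now fixed, so we can compute $\vartheta$ such that $d_i\ge-\log[\mu(\cA_i)\mu(\cB_i)\mu(\cE_i|S_i)]-\zeta$ always holds.

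If the conditional probability of a miss at time $i$ given $(J,S_i)$ is below $\vartheta^3$, then Lemma \ref{box} applies and gives
\[
d_i\ge2\log q+c(U_i,V_i,S_i)-2\zeta .
\]
By Markov's inequality, this condition fails with probability at most $(\lambda+o(1))/\vartheta^3$, and $d_i\ge0$ in any case. For a computably small $\lambda$ and large $n$ we obtain $\E d_i\ge2\log q+\E\,c(U_i,V_i,S_i)-3\zeta$.

Divergence from a product measure is superadditive, and $D(P_{A^n}\|\mu^n)\le n\zeta_L+o(n)$ by continuity of entropy. Thus
\begin{align*}
n(R_1+R_2)&\ge I(J_1;J_2)+I(J;A^n)\\
&=I(J_1;J_2)+D(P_{A^n|J}\|\mu^n|P_J)-D(P_{A^n}\|\mu^n)\\
&\ge I(U^n;V^n)+I(U^n,V^n;S^n)+\sum_i\E d_i-n\zeta-o(n).
\end{align*}
Making $S^n$ exactly uniform changes the right side by $o(n)$. Hence, for every $\pi$,
\begin{equation}\label{c1}
R^*(Q_\pi,0)\ge2\log q+\Psi(c)-4\zeta .
\end{equation}

\subsection{Decorrelation}\label{decor}

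This subsection and the next two prove the following bound. In them, constants are computable from $(B,D)$, and $\e$ is below a computable threshold.

\begin{lemma}\label{main}
For every $n$ and all finitely supported $U,V\in\R^N$, the quantity in \eqref{gain} satisfies $\gamma\le\e^2(F+C\ell^{-1/24})$.
\end{lemma}

We may assume $\gamma\ge0$. We use Talagrand's inequality \cite{Tal} in the following form. If $D(P_{a|O}\|\mathcal N(0,I)|P_O)\le N\alpha$, then $a$ can be coupled with a standard Gaussian vector $a'$, independent of $O$, such that $\|a-a'\|^2\le2\alpha$. In particular, $\|\E[a|O]\|^2\le2\alpha$.

Choose a finite $W$ with $W-(U,V)-G$ that minimizes $I(U;V|W)+\theta I(U,V;W)$. A minimizer exists by Carath\'eodory's theorem and compactness. Put $\delta_1=\Ib(U;V|W)$ and $\delta_2=\Ib(U,V;W)$. Comparison with a constant $W$ gives
\begin{equation}\label{slack}
\delta_1+\theta\delta_2\le\Ib(U;V).
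\end{equation}

Under each conditional law $P_w$ of $(U,V)$, the maximal correlation is at most $\theta$. To see this, let $\phi(U)$ and $\phi'(V)$ have zero mean, unit variance and correlation $\varrho>0$. Split $w$ into two equally likely values with laws $P_w\cdot(1\pm\alpha(\phi+\phi'))$. To second order in $\alpha$, this lowers the entropy of $(U,V)$ by $\alpha^2(1+\varrho)$, and each marginal entropy by at least $\alpha^2(1+\varrho)^2/2$. Up to a constant, the objective is $H(U|W)+H(V|W)-(1+\theta)H(U,V|W)$. Minimality therefore forces $\varrho\le\theta$.

It follows that
\begin{equation}\label{mc}
|\ip{a,b}|\le\theta\|a\|\|b\|
\end{equation}
whenever $a$ is generated from $(W,U)$ and $b$ from $(W,V)$ using independent noises, and one of them has zero mean given $W$.

Let $\bar U=\E[U|W]$ and $U_0=U-\bar U$, define $\bar V$ and $V_0$ in the same way, and put $\Sigma=\bar U+\bar V$. From $U+V=G-\Delta$, Talagrand's inequality and \eqref{mc},
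\[
\|\Sigma\|^2\le C(\delta_2+\delta),\qquad\|U_0\|^2+\|V_0\|^2\le\frac{\|U+V\|^2}{1-\theta}\le C(1+\delta).
\]
Since $B$ is antisymmetric, the conditional means contribute to $\gamma$ the amount
\[
\e\ip{\bar U,\tilde B\Sigma}-\eta\|\bar U\|^2-\e^2\ip{\bar U,D\bar U}\le C\frac{\e^2}{\eta}\|\Sigma\|^2\le\frac{\theta\delta_2+\delta}2 ,
\]
where we used $\e^2\ll\eta$ and $\e^2/\eta\ll\theta$. Put $M_1=U_0$ and $M_2=\tilde BV_0$. With \eqref{slack} we get
\begin{equation}\label{red}
\gamma\le\e\ip{M_1,M_2}-\e^2\ip{M_1,DM_1}-\delta_1-\tfrac12(\theta\delta_2+\delta).
\end{equation}
The first two terms total at most $C\e\theta(1+\delta)$ by \eqref{mc}. As $\gamma\ge0$,
\begin{equation}\label{apriori}
\delta_1+\delta\le C\e^{1.9},\qquad\delta_2+\|\Sigma\|^2\le C\e,\qquad\|M_1\|+\|M_2\|\le C.
\end{equation}

Finally, both $M=M_1$ and $M=M_2$ satisfy
\begin{equation}\label{T}
\|\E[M|W,O]\|^2\le C\big(\Ib(M;O|W)+\e\big)\quad\text{for every random variable }O.
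\end{equation}
For $M_1$, both sides depend only on the law of $(W,U_0,O)$, so we may generate $O$ from $(W,U_0)$ with fresh noise. Then $a=\E[U_0|W,O]$ satisfies
\[
\|a\|^2=\ip{a,G}-\ip{a,V_0}-\ip{a,\Delta}\le C\|a\|\Big(\sqrt{\delta_2+\Ib(U_0;O|W)}+\theta+\sqrt\delta\Big)
\]
by Talagrand's inequality and \eqref{mc}. This proves \eqref{T}. The argument for $V_0$ is the same, and $\tilde B$ and its inverse are bounded.

\subsection{Linear Response}

We next show that, at a random time, the posterior mean of $M$ responds linearly to a further weak observation. Let $M\in\{M_1,M_2\}$, let $\beta$ be an independent standard Brownian motion in $\R^N$, and put
\[
\xi_t=tM+\beta_t,\qquad m_t=\E[M|W,\xi_t].
\]

\begin{lemma}\label{lin}
There is an independent random time $r\le\e^{0.7}$, whose law depends only on $\e$, and a matrix $K$ determined by $(r,W,\xi_r)$ with $0\preceq K\preceq CI$, such that the following holds. For all $s\in[0,\e]$, and every $O$ such that $(W,M,O)$ is independent of $\beta$ and $\Ib(M;O|W)\le C\e^{1.9}$,
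\[
\big\|\E[M|W,O,\xi_{r+s}]-m_r-K(\beta_{r+s}-\beta_r)\big\|^2\le C\e\,\ell^{-1/6}.
\]
Conditional expectations are taken at fixed $r$, and the norm averages over $r$.
\end{lemma}

\begin{IEEEproof}
Put $\Gamma_t=\mathrm{Cov}(M|W,\xi_t)$, $e(t)=\|m_t\|^2$ and $\varphi(t)=e(t)/t$. We use standard facts about Gaussian observations \cite{GSV,Eldan,EM}. The value $\xi_t$ is sufficient for the path up to time $t$, the process $m_t$ is a martingale, and its Jacobian in $\xi_t$ is $\Gamma_t$. Moreover,
\begin{equation}\label{immse}
e'(t)=\|\Gamma_t\|^2,\qquad\Ib(M;\xi_t|W)=\frac12\int_0^t\big(\|M\|^2-e(u)\big)\,du .
\end{equation}
By \eqref{T}, $\varphi(t)\le C$ for $t\ge\e$.

Given $(W,M)$, expand $m_t$ in Hermite polynomials of $\beta_t$:
\[
m_t=\psi_t+A_t\beta_t+h_t .
\]
Here $\psi_t=\E[m_t|W,M]$, Gaussian integration by parts gives $A_t=\E[\Gamma_t|W,M]$, and $h_t$ collects the degrees two and higher. Put $\nu(t)=\|\psi_t\|^2+\|h_t\|^2$, so that $e(t)=t\|A_t\|^2+\nu(t)$.

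\emph{Step 1: bounding $\nu$.} Let $t\in[\e^{0.8},\e^{0.7}]$, and let $(\xi'_t,m'_t)$ be a copy of $(\xi_t,m_t)$ that is conditionally independent given $(W,M)$. By \eqref{immse},
\[
\Ib(\xi_t;\xi'_t|W)=2\Ib(M;\xi_t|W)-\Ib(M;\xi_{2t}|W)\le Ct^2 .
\]
Draw $M^*$ from the posterior of $M$ given $(W,\xi_t)$. Then $(W,M^*)$ has the law of $(W,M)$, so \eqref{T} applies to it, and $\Ib(M^*;\xi_t'|W)\le Ct^2$. Hence
\[
\|\psi_t\|^2=\ip{m_t,m'_t}=\ip{\E[M^*|W,\xi'_t],m'_t}\le C\sqrt{(t^2+\e)\,t}\le C\e^{0.1}t .
\]

Now let $\hat m=\E[m_t+m'_t\,|\,W,M,\xi_t+\xi_t']$. The difference $\xi_t-\xi'_t$ is independent of the conditioning variables. So $\hat m$ is a function of $(W,\xi_t+\xi'_t)$, which makes it an estimator of $M$ at time $2t$. It satisfies $\ip{\hat m,M}=2e(t)$. The degree-$j$ part of $\hat m$ has $4\cdot2^{-j}$ times the squared norm of the degree-$j$ part of $m_t$. Therefore
\[
\|\hat m\|^2\le4\|\psi_t\|^2+2t\|A_t\|^2+\|h_t\|^2=2e(t)+2\|\psi_t\|^2-\|h_t\|^2 .
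\]
Since $e(2t)\ge2\ip{\hat m,M}-\|\hat m\|^2$, we get $\|h_t\|^2\le e(2t)-2e(t)+2\|\psi_t\|^2$. Thus
\begin{equation}\label{nu}
\nu(t)/t\le2\big(\varphi(2t)-\varphi(t)\big)+C\e^{0.1}.
\end{equation}

\emph{Step 2: the covariance is nearly constant.} For $\e\le u\le t$ we have $\ip{m_t,m_u}=e(u)$ and $\ip{A_t\beta_t,m_u}=u\ip{A_t,\Gamma_u}$. So $\ip{A_t,\Gamma_u}\ge\varphi(u)-C\sqrt{\nu(t)/u}$. Also $\|A_t\|^2\le\varphi(t)$ and $\|\Gamma_u\|^2=\varphi(u)+u\varphi'(u)$. Hence
\begin{equation}\label{stab}
\|\Gamma_u-A_t\|^2\le u\varphi'(u)+\varphi(t)-\varphi(u)+C\sqrt{\nu(t)/u}.
\end{equation}

Let $\log t$ be uniform on $[\log\e^{0.8},\log\e^{0.7}]$, an interval of length $\ell/10$, and put $k=\ell^{1/3}$. Because $\varphi$ is bounded, the terms involving $\varphi$ telescope when averaged over $t$. From \eqref{nu}, $\E[\nu(t)/t]\le C/\ell$. For each fixed $\alpha\in[1/k,1]$, the average of \eqref{stab} at $u=\alpha t$ is therefore at most
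\[
C(1+\log k)/\ell+C\sqrt{k/\ell}\le C\ell^{-1/3}.
\]
Given $t$, let $r$ be uniform on $[t/k,2t/k]$. For $u\in[0,\e]$, the ratio $(r+u)/t$ has conditional density at most $k$ and lies in $[1/k,3/k]$. From now on norms also average over $(t,r)$, and we have
\begin{equation}\label{avg}
\|\Gamma_{r+u}-A_t\|^2\le C\ell^{-1/3}\qquad(0\le u\le\e).
\end{equation}

\emph{Step 3: removing large eigenvalues.} Fix $(t,r)$. Let $P$ project onto the eigenvectors of $\Gamma_r$ with eigenvalues $\lambda$ above a constant $C_1$. Apply \eqref{T} to the observation $(\xi_r,PM+\beta')$, where $\beta'$ is a fresh standard Gaussian vector. Linear estimation bounds the left side from below, and Gaussian maximum entropy bounds the right side from above. This gives
\[
\frac1N\E\sum_{\lambda>C_1}\frac{\lambda^2}{1+\lambda}\le Cr+\frac CN\E\sum_{\lambda>C_1}\log(1+\lambda).
\]
For $C_1$ large enough it follows that $\ip{P,\Gamma_r}\le Cr$, and hence $\|P(m_t-m_r)\|^2\le Cr$. The increment $\beta_t-\beta_r$ is independent of $(P,A_t)$, so
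\[
\sqrt{t-r}\,\|PA_t\|\le\|P(m_t-m_r)\|+\|m_r\|+\|A_t\beta_r\|+\sqrt{\nu(t)}\le C\sqrt r+\sqrt{\nu(t)} .
\]
Averaging gives $\|PA_t\|^2\le C\ell^{-1/3}$. Put $K=(I-P)\Gamma_r$. By \eqref{avg},
\begin{equation}\label{KA}
\|K-A_t\|^2\le C\ell^{-1/3}.
\end{equation}

\emph{Step 4: increments.} Expanding the square, and using \eqref{immse} and Gaussian integration by parts,
\[
\|m_{r+s}-m_r-A_t(\beta_{r+s}-\beta_r)\|^2=\int_0^s\Big(\|\Gamma_{r+u}-A_t\|^2+2\ip{\Gamma_{r+u}-\Gamma_{r+s},A_t}\Big)du .
\]
By \eqref{avg} this is at most $C\e\ell^{-1/6}$. By \eqref{KA} we may replace $A_t$ by $K$.

It remains to include $O$. Subtracting the formulas \eqref{immse} with and without conditioning on $O$ gives
\[
\frac12\int_0^\infty\|\E[M|W,O,\xi_u]-m_u\|^2du\le\Ib(M;O|W).
\]
The time $r+s$ has density at most $k\e^{-0.8}$. So replacing $m_{r+s}$ by $\E[M|W,O,\xi_{r+s}]$ introduces a squared error of at most $Ck\e^{1.1}\le C\e\ell^{-1/6}$.
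\end{IEEEproof}

\subsection{Entropy Bounds}\label{entb}

We now finish the proof of Lemma \ref{main}. Apply Lemma \ref{lin} to $M_1$ and $M_2$, with the same $r$ and independent Brownian motions. This gives observations $\xi^j_r$, means $m^j_r$ and matrices $K_j$ for $j=1,2$. Put $\cG=(r,W,\xi^1_r,\xi^2_r)$ and $M_j^\circ=M_j-m^j_r$. Since $\|m^j_r\|\le C\e^{0.35}$, inequality \eqref{mc} gives
\begin{equation}\label{cross}
\ip{M_1,M_2}=\ip{M_1^\circ,M_2^\circ}+O(\e^{1.25}).
\end{equation}

Let $\beta$ now be a third Brownian motion, and define
\[
T_s=s(M_1^\circ+M_2^\circ)+\beta_s,\qquad a_1(s)=\E[M_1^\circ|\cG,V,T_s],\qquad a_2(s)=\E[M_2^\circ|\cG,U,T_s].
\]
Given $(\cG,V)$, observing $T_s$ is equivalent to continuing $\xi^1$ for a time $s$. The same holds for $\xi^2$ given $(\cG,U)$. Lemma \ref{lin} with $O=V$ and $O=U$, which is allowed by \eqref{apriori}, gives
\begin{equation}\label{aj}
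\|a_j(s)-K_j\beta_s\|\le C\sqrt\e\,\ell^{-1/12}\qquad(0\le s\le\e).
\end{equation}

The observations $\xi^1_r$ and $\xi^2_r$ are generated separately from $(W,U)$ and $(W,V)$, so $\delta_1\ge\Ib(U;V|\cG)$. From $I(U;V|\cG,T_\e)\ge0$ we also have
\[
I(U;V|\cG)\ge I(U,V;T_\e|\cG)-I(U;T_\e|\cG,V)-I(V;T_\e|\cG,U).
\]
Apply the integral formula in \eqref{immse} to the three terms. Jensen's inequality gives $\|\E[M_1^\circ+M_2^\circ|\cG,T_s]\|\le\|a_1(s)+a_2(s)\|$. After the squares cancel, we are left with
\begin{equation}\label{HS}
\delta_1\ge\e\ip{M_1^\circ,M_2^\circ}-\int_0^\e\ip{a_1(s),a_2(s)}\,ds\ge\e\ip{M_1^\circ,M_2^\circ}-\frac{\e^2}2\ip{K_1,K_2}-C\e^2\ell^{-1/12}.
\end{equation}

Next we identify the matrices. Let $\Theta$ be a symmetric matrix determined by $\cG$, with operator norm at most $C$. The vector $\e M_j^\circ+\beta_\e$ is determined by the conditioning in $a_j(\e)$. So \eqref{aj} gives
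\begin{equation}\label{quad}
\ip{M_j^\circ,\Theta M_j^\circ}=\frac1\e\ip{a_j(\e),\Theta(\e M_j^\circ+\beta_\e)}=\ip{K_j,\Theta}+O(\ell^{-1/12}).
\end{equation}
Also, $\ip{M_1^\circ,\Theta\tilde B^{-1}M_2^\circ}=\ip{a_1(0),\Theta\tilde B^{-1}M_2^\circ}=O(\sqrt\e)$.

Put $K=K_1$ and $K'=\tilde B^{-1}K_2\tilde B^{-T}$. The sum $U+V$ is within $C\e^{0.35}$ of $M_1^\circ+\tilde B^{-1}M_2^\circ$. By Talagrand's inequality, $\Delta$ is within $C\sqrt\delta$ of a standard Gaussian vector independent of $(U,V,\cG)$. Therefore
\[
\ip{G,\Theta G}=\ip{K+K'+I,\Theta}+O(\ell^{-1/12}).
\]
On the other hand, $\Ib(G;\cG)\le C\e^{0.7}$. So $G$ is within $C\e^{0.35}$ of an $\mathcal N(0,2I)$ vector independent of $\cG$, and $\ip{G,\Theta G}=2\ip{I,\Theta}+O(\e^{0.35})$. Taking $\Theta=K+K'-I$ yields
\[
\|K+K'-I\|^2\le C\ell^{-1/12}.
\]

Let $\hat K$ be $K$ with its eigenvalues capped at one. Then $\|K-\hat K\|$ is the distance from $K-I$ to the negative semidefinite cone, which contains $-K'$. Hence $K$ and $K'$ are within $C\ell^{-1/24}$ of $\hat K$ and $I-\hat K$, respectively. Combining \eqref{red}, \eqref{cross}, \eqref{HS} and \eqref{quad} with $\Theta=D$,
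\[
\gamma\le\e^2\Big(\tfrac12\ip{K,\tilde BK'\tilde B^T}-\ip{K,D}+C\ell^{-1/12}\Big)\le\e^2\big(\E f(\hat K)+C\ell^{-1/24}\big).
\]
Since $f(\hat K)\le F$, Lemma \ref{main} follows.

Now take any law $(U^n,V^n,S^n)$ for the finite problem of Section \ref{gauss}, and draw each $G_i$ independently from its conditional law in the cell $S_i$. Then $G\sim\mathcal N(0,2I)$, and both mutual informations and the expected cost are unchanged. So for every $m$,
\begin{equation}\label{c2}
\Psi(c)/d\ge\tfrac12\log(2e)-\e^2\big(F+C\ell^{-1/24}\big).
\end{equation}

\subsection{Machines That Do Not Halt}\label{matconv}

We use the notation of Section \ref{games}, and suppose that the machine does not halt. We first choose $p_1$ and $p_2$ so that $\cH\le0.7$ for all contractions. Constants in this step are computable from the game.

Let $\alpha^2$ be the sum multiplying $p_2$. Contractions satisfy $\|O-O'^*\|^2\le2-2\re\tau(OO')$. Going around the triangle of three copies shows that each $O^{(i)}_{xa}$ is within $C\alpha$ of the Hermitian part of $O^{(1)}_{xa}$. Substituting this Hermitian part in the first two sums of $\cH$ changes them by at most $C(1+p_1)\alpha$. It produces matrices $0\preceq P_{xa}\preceq I$, and the second sum becomes $\alpha'^2=\sum_x\|\sum_aP_{xa}-I\|^2$.

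Let $E_x$ be $\sum_aP_{xa}$ with its eigenvalues raised to at least one. The matrices $E_x^{-1/2}P_{xa}E_x^{-1/2}$ are within $C\alpha'$ of $P_{xa}$ and sum to at most $I$. Completing them to a measurement cannot lower the value. By Fact \ref{mip},
\[
\cH\le\tfrac12+\big(C\alpha'-p_1\alpha'^2\big)+\big(C(1+p_1)\alpha-p_2\alpha^2\big).
\]
Choosing $p_1$ and then $p_2$ large makes each bracket at most $0.1$.

Constants may now depend on $p_1$ and $p_2$, but not on $\kappa$. Let $S$ be a symmetric contraction with $g(S)\ge g_0$, and put $O_j=S_{jj}$. By \eqref{g}, $\|S_{jk}\|=O(\kappa)$ for $j\ne k$ and $\tau(\Theta_{jj})=O(\kappa^2)$. Consequently $\Theta_{jk}$ and $I-O_k^*O_k$ have normalized trace norm $O(\kappa^2)$. The $(j,k)$ block of $SS^*=I-\Theta$ is
\[
O_jS_{kj}^*+S_{jk}O_k^*+\sum_{l\ne j,k}S_{jl}S_{kl}^*=-\Theta_{jk}.
\]
Multiply by $O_k$, take the trace, and use $S^T=S$. This gives $\tau(S_{jk})=-\tau(S_{jk}^*O_jO_k)+O(\kappa^2)$.

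Put $M_{jk}=\lambda_{jk}I-\bar\lambda_{jk}O_jO_k$. The $(j,k)$ term of \eqref{g} then equals
\[
2\kappa\re\tau(S_{jk}^*M_{jk})-(j-k)^2\|S_{jk}\|^2+O(\kappa^3)\le\frac{\kappa^2\|M_{jk}\|^2}{(j-k)^2}+O(\kappa^3).
\]
By the choice of $\lambda_{jk}$,
\begin{equation}\label{Mjk}
\|M_{jk}\|^2/(j-k)^2\le|w_{jk}|+w_{jk}\re\tau(O_jO_k),
\end{equation}
with equality when $O_j$ and $O_k$ are unitary. Summing, $g(S)\le g_0+\kappa^2\cH+C\kappa^3$. Therefore
\begin{equation}\label{c3}
\sup g\le g_0+0.7\kappa^2+C\kappa^3 .
\end{equation}

\subsection{Comment on Converse}

The secure converse in \cite{SC} bounds each rate separately. Ours keeps the term $I(J_1;J_2)$ in the sum rate. The matrix $K$ describes how the first message uses randomness across different times. Reducing $K$ to its per-letter blocks would discard the noncommutative information on which $F$ depends.

\section{Achievability}

\subsection{Cloud-Mixing with Correlated Codewords}

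The next lemma combines Wyner's soft covering \cite{Wyner,DCS} with the codebook structure of Zhang and Berger \cite{ZB}.

\begin{lemma}\label{cloud}
Let $A=(X,Y,Z)\sim Q$ be a marginal of a finite distribution $P(w,u,v)P(x|w,u)P(y|w,u,v)P(z|w,v)$. Then
\[
R^*(Q,0)\le I(W;A)+I(W,U,V;A)+I(U;V|W).
\]
\end{lemma}

\begin{IEEEproof}
Choose $r_0>I(W;A)$, $r_1>I(U;A|W)$ and $r_2>I(V;A|W)$ with
\[
r_1+r_2>I(U;V|W)+I(U,V;A|W).
\]
The last bound is at least $I(U;A|W)+I(V;A|W)$, so $2r_0+r_1+r_2$ can be arbitrarily close to the claimed rate.

Draw $e^{nr_0}$ independent words $W^n(i)$ from $P_W^n$. For each $i$, draw $e^{nr_1}$ words $U^n(i,j)$ and $e^{nr_2}$ words $V^n(i,l)$ independently from $P_{U|W}^n$ and $P_{V|W}^n$. For a fixed $a^n$, each index triple defines a variable of mean one,
\[
T=\frac{P(u^n,v^n|w^n)}{P(u^n|w^n)P(v^n|w^n)}\cdot\frac{P(a^n|w^n,u^n,v^n)}{Q^n(a^n)} .
\]
Let $\bar T(a^n)$ be its average over all triples. Let $T'$ be $T$ times the indicator that $(w^n,u^n,v^n,a^n)$ is jointly typical. The mean of $T-T'$, averaged over $a^n\sim Q^n$, is the probability of atypicality and tends to zero.

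Terms $T'$ with different $i$ are independent. Suppose two terms share exactly $i$, exactly $(i,j)$, exactly $(i,l)$, or all indices. Conditioning on the shared words bounds their expected product by $e^{n(I+\zeta)}$, where $\zeta$ is arbitrarily small and $I$ is, respectively,
\[
I(W;A),\quad I(W,U;A),\quad I(W,V;A),\quad I(U;V|W)+I(W,U,V;A).
\]
Such pairs make up fractions at most $e^{-nr_0}$, $e^{-n(r_0+r_1)}$, $e^{-n(r_0+r_2)}$ and $e^{-n(r_0+r_1+r_2)}$ of all pairs. So the variance of the average of $T'$ tends to zero uniformly in $a^n$. Hence there are codebooks with $\sum_{a^n}Q^n(a^n)|\bar T(a^n)-1|\to0$.

Select an index triple with probability proportional to the first factor of $T$, and pass its words through the three channels. The output law is $Q^n\bar T$, normalized, which approaches $Q^n$. With $J_1=(i,j)$ and $J_2=(i,l)$, the joint law factors as $P(x^n,j_1)P(y^n,j_2|j_1)P(z^n|j_2)$. This defines a code. Replacing the marginal of $X^n$ by $Q_X^n$ adds a vanishing amount of total variation.
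\end{IEEEproof}

\subsection{Existence of Cascade Codes}

Keep the parameters chosen in Section \ref{tagconv}. Fix a rational $\alpha\in(0,1/4)$. Let the list of targets consist of all $Q_\pi$ whose conditional probabilities $\pi(u,v|s)$ are multiples of $1/\lceil|\U|^2/\alpha\rceil$. Constants here are computable from $(\cS,\U,c)$.

Take an $n$-letter law $P^*$ whose value is within $\alpha$ of $\Psi(c)$, and let $\pi^*$ be its average one-letter marginal. Rounding up shows that some $\pi$ in the list satisfies $\pi\ge(1-\alpha)\pi^*$.

We hide blocks of $P^*$ inside an iid sequence. For large $m$, draw $\lfloor(1-2\alpha)m/n\rfloor$ independent blocks from $P^*$. Independently, draw a multiset of $m$ iid symbols from $\pi$. By the law of large numbers, with probability $1-o(1)$ this multiset contains all the symbols of the blocks. In that case list the blocks first, followed by the remaining symbols of the multiset. Otherwise list the multiset in any order.

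Apply an independent uniform permutation to the list. The result $(U^m,V^m,S^m)$ is exactly iid with law $\pi$. Let $W$ consist of the permutation and an independent marking of each position with probability $\lambda$.

Given $W$, the joint entropy of any subcollection of $U^m,V^m,S^m$ equals the corresponding entropy of the independent blocks, up to $O(\alpha m)+o(m)$. Also $\E_\pi c=\E_{\pi^*}c+O(\alpha)$. For large $m$, therefore,
\begin{equation}\label{blocks}
2I(W;S^m)+I(U^m;V^m|W)+I(U^m,V^m;S^m|W)+m\E_\pi c\le m\big(\Psi(c)+C\alpha\big).
\end{equation}

Extend each $U_i$ and $V_i$ to independent uniform tags $\tilde U_i$ and $\tilde V_i$ with those labels. At unmarked positions, plant these tags as in Section \ref{lines}. At marked positions, draw from $\mu(\cdot|S_i)$. The resulting actions $A^m$ have law $Q_\pi^m$, and $(W,\tilde U^m,\tilde V^m,A^m)$ factors as Lemma \ref{cloud} requires.

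Bound each mutual information with $A^m$ by the conditional divergence from $\mu^m$. Using convexity and \eqref{hide} for the first bound below,
\begin{align*}
I(W;A^m)&\le I(W;S^m)+m\zeta_L,\\
I(W,\tilde U^m,\tilde V^m;A^m)&\le I(W,U^m,V^m;S^m)+m(2\log q+\E_\pi c),\\
I(\tilde U^m;\tilde V^m|W)&=I(U^m;V^m|W).
\end{align*}
Lemma \ref{cloud} for $Q_\pi^m$, together with \eqref{blocks}, gives
\[
R^*(Q_\pi,0)\le2\log q+\Psi(c)+\zeta_L+C\alpha .
\]
With \eqref{c1}, this proves Proposition \ref{p1}.

\subsection{Gaussian Codes}

Fix $n$ and $0\preceq K\preceq I$, and put $K'=I-K$ and $R=K^{1/2}BK'^{1/2}$. Let $g,g'$ be jointly Gaussian standard vectors with $\E[gg'^T]=\e R$. The sum $K^{1/2}g+K'^{1/2}g'$ has covariance $\Theta=I+O(\e)$ in operator norm. Set
\[
U=\Theta^{-1/2}K^{1/2}g,\qquad V=\Theta^{-1/2}K'^{1/2}g',\qquad G=U+V+\Delta,
\]
where $\Delta$ is an independent standard Gaussian vector. Then $G\sim\mathcal N(0,2I)$ and $\delta=0$. With constants computable from $(B,D)$,
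\begin{align*}
\Ib(U;V)&\le-\tfrac1{2N}\log\det(I-\e^2RR^T)=\tfrac12\e^2\|R\|^2+O(\e^4),\\
\e\ip{U,\tilde BV}&=\e^2\|R\|^2+O(\e^{2.05}),\\
\ip{U,DU}&=\ip{K,D}+O(\e).
\end{align*}
Since $\|R\|^2=\tr(KBK'B^T)/N$, we obtain $\gamma\ge\e^2(f(K)-C\e^{0.05})$.

Round each $U_i$ and $V_i$ to the nearest point of $\U$, and replace $G_i$ by its cell $S_i$. Neither mutual information increases. The finite cost is the expectation of $c_\e$ at the rounded points, with $G_i$ redrawn within its cell. Each $U_i$, $V_i$ and $G_i$ is a centered Gaussian vector with covariance at most $2I$. So the mean square changes tend to zero as $m\to\infty$, at a computable rate that is uniform in $n$ and $K$. As $c_\e$ is quadratic, the change in cost does too. For a computably large $m$,
\[
\Psi(c)/d\le\tfrac12\log(2e)-\e^2\big(F-C\e^{0.05}\big).
\]
With \eqref{c2}, choosing $\e$ and then $m$ proves Proposition \ref{p2}.

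\subsection{Machines That Halt}

Take the projections of Fact \ref{mip}. After doubling the dimension we may assume that they are real. Setting all three copies $O^{(i)}_{xa}$ equal to $2P_{xa}-I$ gives real symmetric involutions $O_j$ with $\cH=1$.

Let $O=\bigoplus_jO_j$. Let $\Xi$ have zero diagonal blocks and $\Xi_{jk}=M_{jk}/(j-k)^2$, with $M_{jk}$ as in Section \ref{matconv}. Then $\Xi^T=\Xi$, and $O\Xi$ is anti-Hermitian. Hence
\[
S=O\exp(\kappa O\Xi)=O+\kappa\Xi+\tfrac12\kappa^2\,\Xi O\Xi+\cdots
\]
is symmetric and unitary. Substituting it in \eqref{g}, and using equality in \eqref{Mjk}, gives $g(S)\ge g_0+\kappa^2-C\kappa^3$. For a computably small $\kappa$, this exceeds the bound \eqref{c3} by at least $\kappa^2/10$. By \eqref{Fg}, Proposition \ref{p3} follows. This completes the proof of Theorem \ref{thm}.

\subsection{Comment on Achievability}

In Lemma \ref{cloud}, node 2 uses local randomness to choose the index it forwards, and its own action depends on that choice. This is the mechanism that \cite{SC} identified as missing from the inner bound there. The quantum strategy enters only as the covariance matrix of a classical codeword, and no entanglement is used.

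\section{Extensions}

\subsection{Longer Cascades}

Theorem \ref{thm} holds for the total rate of a cascade with any fixed number of nodes, provided there are at least three. It suffices to give the additional nodes constant actions. With two nodes the region is single-letter \cite{DCS}, and with secrecy it is single-letter for every length \cite{SC}. Three nodes without secrecy is thus the exact point at which computability fails.

\subsection{Remaining Questions}

The alphabets in our instances grow with the Turing machine, and the gap we obtain is additive. We do not know whether the problem is already uncomputable for some fixed alphabets, or whether $R^*(Q,0)$ can be approximated within every factor greater than one.

\end{document}
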